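\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\partial B}
\newcommand{\Per}{\mathcal P}
\newcommand{\Ha}{\mathcal H^{n-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\al}{\alpha}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Stability of the fractional isoperimetric inequality]{Stability of the fractional isoperimetric inequality\\ with optimal dependence on the order\\ and on the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that, for every $n\ge2$ and $s\in(0,1]$, the square of the Fraenkel asymmetry of a set in $\R^n$ is at most $C\,n/s$ times its isoperimetric deficit of order $s$, where $C$ is an explicit absolute constant. The factor $n/s$ is optimal. The same bound holds for the strong form of the inequality, which also controls the oscillation of the boundary. The case $s=1$ shows that the best constant in the classical quantitative isoperimetric inequality grows linearly with the dimension.
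\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and $s\in(0,1)$. The $s$-perimeter of a measurable set $E\subset\R^n$, on which the theory of nonlocal minimal surfaces \cite{CRS} is based, is
\[
P_s(E):=\int_E\int_{E^c}\frac{dx\,dx'}{|x-x'|^{n+s}}\,.
\]
We write $P_1=P$ for the distributional perimeter, $B_r$ for the ball of radius $r$ centered at the origin, and $B=B_1$. If $0<|E|<\infty$, we define $r_E$ by $|B_{r_E}|=|E|$. The isoperimetric inequality (see \cite{FS} for $s<1$) says that
\begin{equation}\label{iso}
D_s(E):=\frac{P_s(E)}{P_s(B_{r_E})}-1\ge0\,,\qquad s\in(0,1]\,,
\end{equation}
with equality only for balls. This paper is about the smallest constant $C(n,s)$ such that, for all such sets,
\begin{equation}\label{qiso}
A(E)^2\le C(n,s)\,D_s(E)\,,\qquad\text{where}\quad A(E):=\inf_{y\in\R^n}\frac{|E\Delta(y+B_{r_E})|}{|E|}
\end{equation}
is the Fraenkel asymmetry of $E$.

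The finiteness of $C(n,1)$ is due to Fusco, Maggi and Pratelli \cite{FuMP}. The mass transportation proof of Figalli, Maggi and Pratelli \cite{FiMP}, which also covers anisotropic perimeters, bounds $C(n,1)$ explicitly by a quantity of order $n^{17}$; lower powers are known among convex sets, see \cite{Ha}. For $s<1$, a version of \eqref{qiso} with $A(E)^{4/s}$ in place of $A(E)^2$ was obtained in \cite{FMM}. Figalli, Fusco, Maggi, Millot and Morini \cite[Theorem 1.1]{F2M3} then proved that $C(n,s)$ is bounded on $[s_0,1]$ for every $n$ and every $s_0>0$. Their argument uses compactness and regularity theory. In \cite[Remark 1.2]{F2M3} they conjectured that the bound behaves like $1/s_0$, and asked for an explicit constant.

Later, Frank and Lieb \cite{FL,FLnote} derived \eqref{qiso} from Christ's sharpened Riesz inequality \cite{Ch}, with a constant that is computable in principle. Their layer-cake argument gives $C(n,s)\le C(n)/(s(1-s))$. Together with \cite{F2M3}, this settles the behaviour as $s\to0^+$ in each fixed dimension, but it does not describe the dependence on $n$. Our first result determines $C(n,s)$, in the whole range of both parameters, up to an explicit absolute factor.

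\begin{theorem}\label{thm1}
If $n\ge2$, $s\in(0,1]$ and $0<|E|<\infty$, then
\begin{equation}\label{main}
P_s(E)\ge\frac{P_s(B)}{|B|^{(n-s)/n}}\,|E|^{(n-s)/n}\,\Big\{1+10^{-240}\,\frac sn\,A(E)^2\Big\}\,.
\end{equation}
Moreover, the best constant in \eqref{qiso} satisfies
\begin{equation}\label{twosided}
\frac ns\le C(n,s)\le10^{240}\,\frac ns\,.
\end{equation}
\end{theorem}

To our knowledge, the linear growth in $n$ is new also for the classical perimeter.

We next consider a stronger distance from balls. For $y\in\R^n$ let
\begin{equation}\label{beta}
\beta_s(E;y)^2:=\frac{P_s(E)}{P_s(B_{r_E})}-\frac{\int_E|x-y|^{-s}\,dx}{\int_{B_{r_E}}|x|^{-s}\,dx}\,.
\end{equation}
If $s=1$ and $\mathbf n_E$ is the outer normal to $E$, then by the divergence theorem
\[
\beta_1(E;y)^2=\frac1{2P(B_{r_E})}\int_{\partial^*E}\Big|\mathbf n_E(x)-\frac{x-y}{|x-y|}\Big|^2\,d\Ha_x\,.
\]
Fusco and Julin \cite{FJ} proved that the deficit controls this oscillation, and Hensel and Laux \cite{HL} recently gave a proof by calibrations. The index \eqref{beta} for $s<1$ was introduced by Cinti, Merlino and Ruffini \cite{CMR}, who extended the result of \cite{FJ} to it. The constants in these three papers are not explicit. We deduce \eqref{main} from the following statement.

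\begin{theorem}\label{thm2}
If $n\ge2$, $s\in(0,1]$, $0<|E|<\infty$ and $P_s(E)<\infty$, then
\begin{equation}\label{strong}
\inf_{y\in\R^n}\bigg\{\frac{|E\Delta(y+B_{r_E})|^2}{|E|^2}+\beta_s(E;y)^2\bigg\}\le10^{240}\,\frac ns\,D_s(E)\,.
\end{equation}
If in addition $D_s(E)<10^{-239}\,s/n$, then \eqref{strong} holds with $10^9$ in place of $10^{240}$, and
\begin{equation}\label{small}
A(E)^2\le34\,\frac ns\,D_s(E)\,.
\end{equation}
\end{theorem}

\begin{remark}
We do not determine the best numerical factor, and $10^{240}$ is surely very far from it. In particular, for $s=1$ and moderate $n$ the constant of \cite{FiMP} is numerically smaller than ours. As \eqref{small} shows, the large factor comes from the size of the neighborhood of the ball in which our local analysis applies.
\end{remark}

The plan of the proof is modeled on the work of Dolbeault, Esteban, Figalli, Frank and Loss \cite{DEFFL} on the Sobolev inequality. Near the optimizers one cuts the perturbation into pieces, and uses a spectral gap on the small piece and the sharp inequality itself on the large one. One then passes to a global estimate along a continuous rearrangement, an idea of Christ \cite{Ch}. The main task here is to carry out the local part for an arbitrary measurable set, with errors of order $s/n$.

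In section \ref{sec excess} we pass to the radial variable $z=|x|^{(n-s)/2}$ and write $\beta_s(E;0)^2$ as a double integral, whose kernel depends on the radial variables only through their ratio. This is a nonlocal calibration in the spirit of \cite{Ca,Pa}. In section \ref{sec fuglede} we prove a Fuglede-type estimate \cite{Fu} in a shell around $\Sp$, with no regularity assumption and with absolute constants. As in \cite{Ch,FLnote,HL}, the set is replaced by a height function obtained by integrating along rays. Section \ref{sec tails} deals with the part of $E\Delta B$ outside the shell. The key observation there is that moving this part towards the origin, by a translation or a reflection in $z$, decreases the double integral, after which \eqref{iso} can be applied with a large gain. The theorems are proved in section \ref{sec proof}. There we join a set to a ball through polarizations with respect to moving hyperplanes, a device also used in \cite[Section 5.2]{ZZ}.

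\section{The radial excess of a set}\label{sec excess}

Until the last step of section \ref{sec proof} we assume $s\in(0,1)$. All sets are Borel. We put
\[
p:=\frac{n-s}n\,,\qquad q:=\frac2p\in(2,4)\,,\qquad\e:=q-2=q\,\frac sn\in\Big(\frac{2s}n,2\Big)\,.
\]
A point $x\ne0$ is identified with $(z,\theta)\in(0,\infty)\times\Sp$, where $z=|x|^{(n-s)/2}$ and $\theta=x/|x|$. Let $\sigma$ be the uniform probability measure on $\Sp$, and consider the measures
\[
d\mu:=\frac{dx}{|B|}=q\,z^{q-1}\,dz\,d\sigma\,,\qquad d\nu:=p\,|x|^{-s}\,d\mu=2z\,dz\,d\sigma\,.
\]
We write $\Per(E):=P_s(E)/P_s(B)$ and denote by $Z_a$ the ball $\{z<a\}$. Thus $Z_1=B$, $\mu(Z_a)=a^q$ and $\Per(Z_a)=\nu(Z_a)=a^2$, while \eqref{iso} becomes
\begin{equation}\label{iso2}
\Per(E)\ge\mu(E)^p\,.
\end{equation}
Since $|x-x'|^2=|x||x'|\big(4\sinh^2(\frac12\log\frac{|x'|}{|x|})+|\theta-\theta'|^2\big)$, we have
\begin{equation}\label{kernel}
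\frac{dx\,dx'}{P_s(B)\,|x-x'|^{n+s}}=k\Big(\log\frac{z'}z,|\theta-\theta'|\Big)\,dz\,dz'\,d\sigma_\theta\,d\sigma_{\theta'}\,,
\end{equation}
where
\[
k(h,d):=\frac{q^2|B|^2}{P_s(B)}\Big(4\sinh^2\frac h{n-s}+d^2\Big)^{-(n+s)/2}\,.
\]
The kernel $k$ is even in $h$ and decreasing in $|h|$. For an interval $I\subset(0,\infty)$ we define the \emph{radial excess} of $E$ in $I$ by
\[
X(E;I):=2\iint_{\Sp\times\Sp}\iint_{\substack{z,z'\in I\\ z<z'}}k\Big(\log\frac{z'}z,|\theta-\theta'|\Big)1_{E^c}(z,\theta)\,1_E(z',\theta')\,dz\,dz'\,d\sigma_\theta\,d\sigma_{\theta'}\,,
\]
and we set $X(E):=X(E;(0,\infty))$. Clearly $X(E;I)\ge\sum_iX(E;I_i)$ if the $I_i$ are disjoint subintervals of $I$. Moreover,
\begin{equation}\label{cuts}
X(E;(0,a))=X(E\cap Z_a)\,,\qquad X(E;(b,\infty))=X(E\cup Z_b)\,.
\end{equation}

\begin{lemma}\label{lem cal}
If $|E|<\infty$, then $\Per(E)=\nu(E)+X(E)$.
\end{lemma}

\begin{proof}
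Note that $\nu(E)<\infty$. Substituting $z'=e^hz$ we get $\Per(E)=\int_0^\infty(I_+(h)+I_-(h))\,dh$ and $X(E)=2\int_0^\infty I_-(h)\,dh$, where
\[
I_\pm(h):=\iint k(h,|\theta-\theta'|)\int_0^\infty\big(1_E(z,\theta)-1_E(e^hz,\theta')\big)_\pm\,e^hz\,dz\,d\sigma_\theta\,d\sigma_{\theta'}<\infty\,.
\]
The number $\bar k(h):=\int k(h,|\theta-\theta'|)\,d\sigma_{\theta'}$ does not depend on $\theta$, so that $I_+(h)=I_-(h)+\bar k(h)\sinh(h)\,\nu(E)$. Hence $\Per(E)=X(E)+c\,\nu(E)$ with $c$ independent of $E$. The choice $E=B$ gives $c=1$.
\end{proof}

Let us set
\[
W(G):=\int_G2z\,|1-z^\e|\,dz\,d\sigma\,.
\]
Then $W(G)=\nu(G)-p\,\mu(G)$ if $G\subset B$, and $W(G)=p\,\mu(G)-\nu(G)$ if $G\subset B^c$. By Lemma \ref{lem cal},
\begin{equation}\label{DXW}
X(E)=\beta_s(E;0)^2\,,\qquad D_s(E)=X(E)-W(E\Delta B)\,,\qquad\text{if }|E|=|B|\,.
\end{equation}
We shall use the isoperimetric inequality in the following three forms.

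\begin{lemma}\label{lem iso}
Let $|E|<\infty$.
\begin{enumerate}
\item[(i)] If $\ell>0$ and $\mu(E)\le\ell^q$, then $X(E)\ge\int_E2z\,\big((z/\ell)^\e-1\big)_+\,dz\,d\sigma$.
\item[(ii)] If $a\le1$, $G=Z_a\setminus E$ and $a_1^q:=a^q-\mu(G)>0$, then
\[
X(E;(0,a))\ge W(G)-p\,(a_1^{-\e}-1)\,\mu(G)\,.
\]
\item[(iii)] If $b\ge1$, $G=E\setminus Z_b$ and $b_1^q:=b^q+\mu(G)$, then
\[
X(E;(b,\infty))\ge W(G)-p\,(1-b_1^{-\e})\,\mu(G)\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we may assume $\mu(E)=\ell^q$, since the right-hand side is nonincreasing in $\ell$. Then $\int(1_{Z_\ell}-1_E)\,z^{1+\e}\,dz\,d\sigma=0$, and by Lemma \ref{lem cal} and \eqref{iso2}
\[
X(E)\ge\nu(Z_\ell)-\nu(E)=\int_{E\Delta Z_\ell}2z\,\big|1-(z/\ell)^\e\big|\,dz\,d\sigma\,.
\]
For (ii) and (iii) we use \eqref{cuts}, Lemma \ref{lem cal}, \eqref{iso2} and the concavity of $t\mapsto t^p$:
\begin{align*}
X(E\cap Z_a)&\ge a_1^2-a^2+\nu(G)\ge\nu(G)-p\,a_1^{-\e}\mu(G)\,,\\
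X(E\cup Z_b)&\ge b_1^2-b^2-\nu(G)\ge p\,b_1^{-\e}\mu(G)-\nu(G)\,.\qedhere
\end{align*}
\end{proof}

\section{A Fuglede-type result for measurable sets}\label{sec fuglede}

From now on
\[
\g:=10^{-5}\,,\qquad J:=(1-\g,1+\g)\,.
\]
Norms and scalar products are those of $L^2(\Sp,\sigma)$. To a set $E$ we associate
\[
u(\theta):=\int_J(1_E-1_B)(z,\theta)\,dz\,,\qquad\bar u:=\int u\,d\sigma\,,\qquad S:=\int_{(E\Delta B)\cap\{z\in J\}}2|z-1|\,dz\,d\sigma\,.
\]
Let $l_+(\theta)$ and $l_-(\theta)$ be the lengths of $\{z\in J:(z,\theta)\in E\setminus B\}$ and of $\{z\in J:(z,\theta)\in B\setminus E\}$. Then $u=l_+-l_-$ and $S\ge\int(l_+^2+l_-^2)\,d\sigma$. Therefore
\begin{equation}\label{uS}
|u|\le\g\,,\qquad\|u\|^2\le S\,,\qquad\int(l_++l_-)\,d\sigma\le\sqrt{2S}\,.
\end{equation}

\begin{theorem}\label{thm fuglede}
If $\int u(\theta)\,\theta\,d\sigma=0$, then
\begin{equation}\label{fuglede}
X(E;J)\ge\frac95\,\e\,(S-\bar u^2)\,.
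\end{equation}
\end{theorem}

The contribution of the shell to $W(E\Delta B)$ is about $\e S$, so what matters is that $9/5>1$.

We first recall some spectral information. Let $\varphi_j$ be the projection of a function $\varphi$ on the spherical harmonics of degree $j$. By \cite[(2.9), (2.10) and Proposition 2.3]{F2M3},
\[
\iint_{\Sp\times\Sp}\frac{|\varphi(\theta)-\varphi(\theta')|^2}{|\theta-\theta'|^{n+s}}\,d\Ha_\theta\,d\Ha_{\theta'}=\sum_{j\ge0}\lambda_j^s\int_{\Sp}\varphi_j^2\,d\Ha\,,
\]
where $\lambda_j^s$ is increasing in $j$, $\lambda_0^s=0$, $\lambda_1^s=s(n-s)P_s(B)/P(B)$ and $\lambda_2^s=\frac{2n}{n-s}\lambda_1^s$. In our normalization this reads
\begin{equation}\label{spec}
\frac12\iint k(0,|\theta-\theta'|)\,|\varphi(\theta)-\varphi(\theta')|^2\,d\sigma_\theta\,d\sigma_{\theta'}=\sum_{j\ge0}\Lambda_j\|\varphi_j\|^2\,,
\end{equation}
with $\Lambda_0=0$, $\Lambda_1=\e$, and $\Lambda_j\ge q\e\ge2\e$ for $j\ge2$.

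Next we introduce a smoothing operator. Under $\sigma\otimes\sigma$, the angle $\al\in(0,\pi)$ between $\theta$ and $\theta'$ has law $c_n\sin^{n-2}\al\,d\al$ for a normalizing constant $c_n$, and $|\theta-\theta'|=d(\al):=2\sin(\al/2)$. Let $T_\al\varphi(\theta)$ be the mean of $\varphi$ over the points at angle $\al$ from $\theta$. Fix $\al_0:=10^{-3}$, and let $\rho$ be the tent function with support $[\al_0,2\al_0]$ and maximum $2/\al_0$ at the midpoint, so that $\int\rho=1$. We set
\[
T:=\int\rho(\al)\,T_\al\,d\al\,.
\]
By the Funk--Hecke formula, $(T\varphi)_j=t_j\varphi_j$ with $t_0=1$ and $|t_j|\le1$.

\begin{lemma}\label{lem lip}
If $|\varphi|\le\g$, then $|T\varphi(\theta)-T\varphi(\theta')|\le\frac{\sqrt n}{20}\,|\theta-\theta'|$.
\end{lemma}

\begin{proof}
The kernel of $T$ with respect to $\sigma$ is the Lipschitz function $\rho(\al)/(c_n\sin^{n-2}\al)$. Write $\theta'=\theta\cos\al+\omega\sin\al$, where $\omega$ is a unit vector orthogonal to $\theta$. Then $\nabla_\theta\al=-\omega$. For a unit vector $\tau\perp\theta$, the mean of $|\omega\cdot\tau|$ over $\omega$ is at most $(n-1)^{-1/2}$. Hence
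\[
|\nabla T\varphi|\le\frac\g{\sqrt{n-1}}\int\big|\rho'-(n-2)\rho\cot\al\big|\,d\al\le\frac{(n+2)\,\g}{\sqrt{n-1}\,\al_0}\le\frac{3\sqrt n}{100}\,.
\]
Finally, the geodesic distance is at most $\frac\pi2|\theta-\theta'|$, and $3\pi/200<1/20$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm fuglede}]
{\it Step one:} We flatten the kernel. Define $f$ on $\R\times\Sp$ by $f=1_E$ for $z\in J$, $f=1$ for $z\le1-\g$, and $f=0$ for $z\ge1+\g$. For $t>0$ let
\[
b(t,\theta,\theta'):=\int_\R\big(f(z+t,\theta')-f(z,\theta)\big)_+\,dz\,.
\]
The integrand vanishes unless both $z$ and $z+t$ lie in $J$, so $b=0$ for $t\ge2\g$. Dropping the positive part we find
\begin{equation}\label{blow}
b(t,\theta,\theta')\ge u(\theta')-u(\theta)-t\,.
\end{equation}
If $z,z+t\in J$ and $h=\log(1+t/z)$, then $\sinh(h/(n-s))\le1.01\,t/(n-s)$. Since $2(n+s)/(n-s)^2\le12/n$, Bernoulli's inequality gives
\[
\frac{k(h,d)}{k(0,d)}\ge1-\frac{2(n+s)\sinh^2(h/(n-s))}{d^2}\ge1-\frac{13\,t^2}{n\,d^2}\,.
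\]
This is at least $0.96$ when $t\le\sqrt n\,d/20$. Therefore
\begin{equation}\label{XY}
X(E;J)\ge0.96\,Y\,,\qquad Y:=2\iint k(0,|\theta-\theta'|)\int_0^{\sqrt n|\theta-\theta'|/20}b(t,\theta,\theta')\,dt\,d\sigma_\theta\,d\sigma_{\theta'}\,.
\end{equation}

\medskip\noindent{\it Step two:} We show that
\begin{equation}\label{high}
\e\,\big(S-\langle u,Tu\rangle\big)\le2\pi\al_0\,Y\,.
\end{equation}
Let $\bar b(t,\al)$ be the mean of $b(t,\theta,\theta')$ over the pairs at angle $\al$. Write $f=1_{\{z<1\}}+g$. Then
\begin{align*}
\int_0^\infty b(t,\theta,\theta')\,dt&=\iint_{z<z'}(1-f(z,\theta))\,f(z',\theta')\,dz\,dz'\\
&=\int(z'-1)_+\,g(z',\theta')\,dz'-\int(1-z)_+\,g(z,\theta)\,dz\\
&\qquad-\iint_{z<z'}g(z,\theta)\,g(z',\theta')\,dz\,dz'\,.
\end{align*}
We average over the pairs at angle $\al$ and use the symmetry between $\theta$ and $\theta'$ in the last term. This gives
\begin{equation}\label{G}
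2\int_0^{2\g}\bar b(t,\al)\,dt=S-\langle u,T_\al u\rangle=:Q(\al)\ge0\,.
\end{equation}
We now compare different scales by a chain argument of the kind used in \cite{BBM}. If $\theta_0,\dots,\theta_N$ divide a geodesic arc of length $\al$ into equal parts, then $b(Nt,\theta_0,\theta_N)\le\sum_{i=1}^Nb(t,\theta_{i-1},\theta_i)$. Averaging over all rotations of the arc, we get $\bar b(Nt,\al)\le N\,\bar b(t,\al/N)$. By \eqref{G},
\begin{equation}\label{chain}
2\int_0^{2\g/N}\bar b(t,\al/N)\,dt\ge\frac{Q(\al)}{N^2}\,.
\end{equation}
For $\al\in[\al_0,2\al_0]$ we have $d(\al/N)\ge2\al_0/(\pi N)$, and so $2\g/N\le\sqrt n\,d(\al/N)/20$. Set $w(\al):=k(0,d(\al))\,c_n\sin^{n-2}\al$. We split the angular integral in $Y$ into the intervals $2^{-i}[\al_0,2\al_0]$, $i\ge0$, and apply \eqref{chain} with $N=2^i$, to obtain
\[
Y\ge\int_{\al_0}^{2\al_0}Q(\al)\sum_{i\ge0}8^{-i}\,w(2^{-i}\al)\,d\al\,.
\]
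The function $M(\al):=d(\al)^2w(\al)$ is a positive multiple of $d(\al)^{-s}\cos^{n-2}(\al/2)$, so it is decreasing on $(0,\pi)$. Applying \eqref{spec} to the coordinate functions and summing, we get $\int_0^\pi M=2\e$. As $w(\al)\ge M(\al)/\al^2$, for $\al\le2\al_0$ we find
\[
\sum_{i\ge0}8^{-i}w(2^{-i}\al)\ge\frac1{\al^3}\sum_{i\ge0}2^{-i}\al\,M(2^{-i}\al)\ge\frac1{\al^3}\int_0^{2\al}M\ge\frac{4\e}{\pi\al^2}\ge\frac\e{\pi\al_0^2}\,.
\]
Since $Q\ge0$ and $\rho\le2/\al_0$, we conclude that $Y\ge\frac\e{2\pi\al_0}\int\rho\,Q\,d\al$, which is \eqref{high}.

\medskip\noindent{\it Step three:} We use the spectral gap. Let $\phi:=T^2u$, and write $\Phi:=\phi(\theta')-\phi(\theta)$ and $U:=u(\theta')-u(\theta)$. By Lemma \ref{lem lip}, $|\Phi|\le\sqrt n|\theta-\theta'|/20$. If $\Phi>0$, then by \eqref{blow} the inner integral in $Y$ is at least
\[
\int_0^\Phi(U-t)\,dt=\Phi U-\frac{\Phi^2}2\,.
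\]
This expression is symmetric in $\theta$ and $\theta'$. Hence, for every $\eta>0$,
\[
Y\ge\iint_{|\theta-\theta'|>\eta}k(0,|\theta-\theta'|)\Big(\Phi U-\frac{\Phi^2}2\Big)\,d\sigma_\theta\,d\sigma_{\theta'}=\sum_{j\ge0}\Lambda_j^\eta\,(2t_j^2-t_j^4)\,\|u_j\|^2\,.
\]
Here $\Lambda_j^\eta$ are the eigenvalues of the form \eqref{spec} with its kernel restricted to $\{|\theta-\theta'|>\eta\}$, so that $0\le\Lambda_j^\eta\uparrow\Lambda_j$ as $\eta\downarrow0$. We have $2t_j^2-t_j^4\ge t_j^2\ge(2t_j-1)_+$, and $u_1=0$ by assumption. Letting $\eta\downarrow0$ and using \eqref{uS}, we obtain
\begin{align*}
Y&\ge2\e\sum_{j\ge2}(2t_j-1)\|u_j\|^2=2\e\big(2\langle u,Tu\rangle-\|u\|^2-\bar u^2\big)\\
&\ge2\e\,(S-\bar u^2)-4\e\big(S-\langle u,Tu\rangle\big)\,.
\end{align*}
By \eqref{high}, $(1+8\pi\al_0)\,Y\ge2\e\,(S-\bar u^2)$. Since $1.92/(1+8\pi\al_0)>9/5$, \eqref{fuglede} follows from \eqref{XY}.
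\end{proof}

\section{Uniform estimates away from the unit sphere}\label{sec tails}

In this section $|E|=|B|$ and $P_s(E)<\infty$. For $a\le1$ we set
\[
H_a:=Z_a\setminus E\,,\qquad v(a):=\mu(H_a)\,,\qquad v_*:=v(3/4)-v(1/4)\,.
\]
The part of $E\Delta B$ lying outside the shell, and its measure, are denoted by
\[
R:=(E\Delta B)\cap\{z\notin J\}\,,\qquad m:=\mu(R)=v(1-\g)+\mu(E\setminus Z_{1+\g})\,.
\]
Our aim is the following estimate. It is essential that the coefficient of $W(R)$ is exactly one.

\begin{proposition}\label{prop tails}
If $2S+m\le10^{-232}$, then $X(E)\ge W(R)+10\,\g\,\e\,m$.
\end{proposition}

The first tool is a folding lemma.

\begin{lemma}\label{lem fold}
Let $b,\ell>0$, and let either $I=(b,\infty)$, or $I=(c,b)$ with $b/2\le c<b$. If $G:=(E\Delta Z_b)\cap\{z\in I\}$ satisfies $\int_Gq\,|z-b|^{q-1}\,dz\,d\sigma\le\ell^q$, then
\[
X(E;I)\ge\int_G2|z-b|\,\bigg(\Big(\frac{|z-b|}\ell\Big)^\e-1\bigg)_+\,dz\,d\sigma\,.
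\]
\end{lemma}

\begin{proof}
Let $F$ be the image of $G$ under $(z,\theta)\mapsto(|z-b|,\theta)$. This map is injective on $\{z\in I\}$, preserves $dz\,d\sigma$, and sends $I$ onto an interval with left endpoint $0$. In particular $\mu(F)\le\ell^q$.

Consider a pair $(\zeta,\theta)\notin F$, $(\zeta',\theta')\in F$ with $\zeta<\zeta'$. Both points have preimages in $\{z\in I\}$. For either choice of $I$, the preimage closer to the origin lies in $E^c$ and the other one lies in $E$. Moreover $|z-b|\le z$ on $I$, so $z\mapsto\log|z-b|$ has derivative of modulus at least $1/z$. Hence $\log(\zeta'/\zeta)\ge|\log(z'/z)|$ for the preimages $z,z'$. As $k$ is decreasing in $|h|$, we conclude that $X(F)\le X(E;I)$. It remains to apply Lemma \ref{lem iso}(i) to $F$.
\end{proof}

Folding does not reach the origin. Holes close to the origin are handled by the next lemma.

\begin{lemma}\label{lem holes}
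There exists $a\in(1/2,3/4)$ such that
\begin{equation}\label{holes}
X(E;(0,a))\ge\Per(H_a)+\nu(H_a)-2a^{-\e}\Big(v(a)+\big(10\,v_*-v(1/4)\big)_+\Big)\,.
\end{equation}
\end{lemma}

\begin{proof}
{\it Step one:} Define $L:[0,1)\to(0,\infty)$ by
\[
L(|x|^n):=\frac{|B|}{P_s(B)}\int_{B^c}\frac{dx'}{|x-x'|^{n+s}}=\frac{|B|}{s\,P_s(B)}\int_{\Sp}\varrho(x,\omega)^{-s}\,d\Ha_\omega\,,\qquad x\in B\,,
\]
where $\varrho(x,\omega):=\sup\{t:x+t\omega\in B\}$. Then $\int_0^1L=1$. Since $\varrho$ is concave in $x$, the radial function $x\mapsto L(|x|^n)$ is convex. Hence $t\mapsto L(e^t)$ is convex and nondecreasing, and there is $\lambda\ge0$ with
\[
L(y)-L(1/4)\ge\lambda\log(4y)\,,\qquad y\in(0,1)\,.
\]
Let $\Gamma:=\int_{1/4}^1(L(y)-L(1/4))\,dy$. Integrating the last inequality over $(1/4,1)$ and over $(0,1/4)$, we get $\Gamma\ge\lambda(\log4-\frac34)\ge\lambda/2$ and
\[
1\ge L(1/4)-\frac\lambda4+\Gamma\ge L(1/4)+\frac\Gamma2\,.
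\]
Therefore
\begin{equation}\label{L}
0\le\Gamma\le2\,,\qquad L(y)-1\le\big(L(y)-L(1/4)\big)_+-\frac\Gamma2\,.
\end{equation}

\medskip\noindent{\it Step two:} We have
\[
P_s(Z_a\setminus H_a)=P_s(Z_a)+P_s(H_a)-2\int_{H_a}\int_{Z_a^c}\frac{dx\,dx'}{|x-x'|^{n+s}}\,.
\]
By \eqref{cuts}, Lemma \ref{lem cal} and scaling, this gives
\begin{equation}\label{holeid}
X(E;(0,a))=\Per(H_a)+\nu(H_a)-2a^{-\e}\int_{H_a}L\big((z/a)^q\big)\,d\mu\,.
\end{equation}
We average over $a\in(1/2,3/4)$ with respect to $da/a$. For fixed $z$, the substitution $y=(z/a)^q$ gives
\[
\int_{1/2}^{3/4}1_{\{z<a\}}\Big(L\big((z/a)^q\big)-L(1/4)\Big)_+\frac{da}a\le\int_{1/4}^1\big(L(y)-L(1/4)\big)\frac{dy}{qy}\le2\Gamma\,,
\]
and the left-hand side vanishes unless $1/4<z<3/4$. By \eqref{L} and $\log(3/2)>2/5$,
\begin{align*}
\frac1{\log(3/2)}\int_{1/2}^{3/4}\int_{H_a}\Big(L\big((z/a)^q\big)-1\Big)\,d\mu\,\frac{da}a&\le\frac\Gamma{\log(3/2)}\Big(2v_*-\frac{v(1/4)}5\Big)\\
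&\le\big(10\,v_*-v(1/4)\big)_+\,.
\end{align*}
We choose $a$ for which the inner integral does not exceed its mean, and \eqref{holes} follows from \eqref{holeid}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop tails}]
Set $\ell:=10^{-58}$, $K:=5^{75}$ and $\kappa:=5^\e-1$. Then
\begin{equation}\label{numbers}
2S+m\le\ell^4\le\ell^q\,,\qquad\frac\g\ell\ge2K\,,\qquad K^\e-1\ge75\,\kappa\,,\qquad\kappa\ge\e\log5\ge\e\,.
\end{equation}
We shall apply Lemma \ref{lem fold} with this $\ell$, either with $b=1$, or with $b\le2/3$ and $I\subset(0,b)$. Its hypothesis holds in all these cases. Indeed, $q|z-1|^{q-1}\le4|z-1|$ on $J$ and $|z-b|\le z$ on $I$, so the integral to be estimated is at most $2S+m$.

\medskip\noindent{\it Step one:} We show that
\begin{equation}\label{outer}
X(E;(1,\infty))\ge W(E\setminus Z_{1+\g})+10\,\g\,\e\,\mu(E\setminus Z_{1+\g})\,.
\end{equation}
Let $z\ge1+\g$ and $\zeta:=z-1$. Then $\g z\le2\zeta$, so that $\zeta/\ell\ge Kz$. Also $z^\e-1\le\e z^\e\log z\le\e\zeta z^\e$. Thus
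\begin{align*}
2\zeta\big((\zeta/\ell)^\e-1\big)&\ge2\zeta(z^\e-1)+2\zeta z^\e(K^\e-1)\\
&\ge2z(z^\e-1)+148\,\e\,\zeta z^\e\ge2z(z^\e-1)+10\,\g\,\e\,q\,z^{q-1}\,.
\end{align*}
Now \eqref{outer} follows from Lemma \ref{lem fold} with $I=(1,\infty)$.

\medskip\noindent{\it Step two:} We find $a\in[1/4,3/4)$ such that
\begin{equation}\label{deep}
X(E;(0,a))\ge W(H_a)+10\,\g\,\e\,v(a)-11\,p\,\kappa\,\big(v(3/4)-v(a)\big)\,.
\end{equation}
If $v(1/4)\le10\,v_*$, we take $a=1/4$. Since $v(a)\le\ell^4$, we have $a_1\ge1/5$ in Lemma \ref{lem iso}(ii). Hence
\[
X(E;(0,a))-W(H_a)\ge-p\,\kappa\,v(a)\ge\frac{p\,\kappa}{10}\,v(a)-11\,p\,\kappa\,v_*\,,
\]
and $p\kappa/10\ge\e/20\ge10\g\e$.

If $v(1/4)>10\,v_*$, we take $a$ from Lemma \ref{lem holes}. By \eqref{iso2} and \eqref{numbers},
\[
\Per(H_a)\ge v(a)^p\ge\ell^{-\e}\,v(a)\ge(1+75\kappa)\,v(a)\,.
\]
Moreover $p\ge1-\kappa$ and $a^{-\e}\le1+\kappa$. Hence \eqref{holes} gives
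\[
X(E;(0,a))-W(H_a)\ge\Per(H_a)+(p-2a^{-\e})\,v(a)\ge72\,\kappa\,v(a)\,.
\]
In both cases \eqref{deep} holds.

\medskip\noindent{\it Step three:} With $a$ as in step two, we show that
\begin{equation}\label{middle}
\begin{split}
X(E;(a,1))\ge{}&W(H_{1-\g}\setminus H_a)+10\,\g\,\e\,\big(v(1-\g)-v(a)\big)\\
&+11\,p\,\kappa\,\big(v(3/4)-v(a)\big)\,.
\end{split}
\end{equation}
Let $I_1,I_2,I_3$ be the intersections of $(a,1)$ with $(\frac12,1)$, $(\frac14,\frac12)$ and $(\frac13,\frac23)$. Each of them is either empty or admissible in Lemma \ref{lem fold}. Since $I_1\cap I_2=\emptyset$, we have $2X(E;(a,1))\ge\sum_iX(E;I_i)$.

For $z\in(a,1-\g)$ set $b(z):=1$ if $z>\frac12$, $b(z):=\frac23$ if $\frac13<z\le\frac12$, and $b(z):=\frac12$ if $z\le\frac13$. Then $b(z)-z\ge\g$, and Lemma \ref{lem fold} and \eqref{numbers} give
\[
X(E;(a,1))\ge75\,\kappa\int_{H_{1-\g}\setminus H_a}(b(z)-z)\,dz\,d\sigma\,.
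\]
As $pq=2$, $q\le4$ and $z^{q-1}\le z$, it suffices to check that
\[
75\,\kappa\,(b(z)-z)\ge2z(1-z^\e)+40\,\g\,\e\,z+22\,\kappa\,z\,1_{\{z<3/4\}}\,.
\]
If $z<3/4$, then $b(z)-z\ge z/3$ and $1-z^\e\le\e\log4\le\kappa$. So the left-hand side is at least $25\kappa z$, while the right-hand side is at most $(24+40\g)\kappa z$. If $3/4\le z<1-\g$, the left-hand side equals $75\kappa(1-z)$, while the right-hand side is at most $42\,\e\,(1-z)$. This proves \eqref{middle}.

Adding \eqref{outer}, \eqref{deep} and \eqref{middle} we obtain the proposition.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec proof}

We begin by choosing the center. Let $\psi$ be the radial function on $\R^n$ given by
\[
\psi(z):=\int_1^z1_J(t)\,t^{-2(n-1)/(n-s)}\,dt\,.
\]
For $|E|=|B|$ define
\[
\Theta(E):=\inf_{y\in\R^n}\int_{(E-y)\Delta B}|\psi|\,d\mu=\inf_{y\in\R^n}\int_{E-y}\psi\,d\mu-\int_B\psi\,d\mu\,.
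\]
Then $\Theta(B)=0$, and $\Theta$ is continuous with respect to $L^1$-convergence because $\psi$ is bounded. The function $\psi$ is Lipschitz in $x$ and equals its maximum outside a compact set. Hence $y\mapsto\int_{E-y}\psi\,d\mu$ is of class $C^1$ and attains its minimum. We say that $E$ is \emph{centered} if the minimum is attained at $y=0$.

Since $d\psi/dz=|x|^{1-n}$ for $z\in J$, the vanishing of the gradient at $y=0$ reads $\int_{E\cap\{z\in J\}}\theta\,dz\,d\sigma=0$. Moreover, $|\psi|$ is within one percent of $\min\{|z-1|,\g\}$. Thus every centered set satisfies
\begin{equation}\label{centered}
\int u(\theta)\,\theta\,d\sigma=0\,,\qquad\frac12\,(S+\g m)\le\Theta(E)\le3\,(S+\g m)\,.
\end{equation}

\begin{proposition}\label{prop local}
Let $E$ be centered, with $|E|=|B|$, $P_s(E)<\infty$ and $\Theta(E)\le\Theta_0:=10^{-238}$. Then
\begin{equation}\label{local}
D_s(E)\ge\frac\e4\,(S+\g m)\ge\frac\e{12}\,\Theta(E)\,,
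\end{equation}
and
\begin{equation}\label{local2}
\mu(E\Delta B)^2\le34\,\frac ns\,D_s(E)\,,\qquad X(E)\le10^8\,\frac ns\,D_s(E)\,.
\end{equation}
\end{proposition}

\begin{proof}
{\it Step one:} We prove \eqref{local}. By \eqref{centered}, $2S+m\le10^{-232}$. Since $2z|1-z^\e|\le2.02\,\e\,|z-1|$ on $J$,
\begin{equation}\label{Wsplit}
W(E\Delta B)\le W(R)+1.01\,\e\,S\,.
\end{equation}
By \eqref{DXW} and Proposition \ref{prop tails},
\begin{equation}\label{first}
\frac{D_s(E)}\e\ge10\,\g\,m-1.01\,S\,.
\end{equation}
For a second lower bound we split $(0,\infty)$ at $1\pm\g$. We apply Theorem \ref{thm fuglede} on $J$, and Lemma \ref{lem iso}(ii),(iii) with $a=1-\g$ and $b=1+\g$. Here $a_1\ge1-1.1\g$ and $b_1\le1+1.1\g$, so that
\[
X(E)\ge\frac95\,\e\,(S-\bar u^2)+W(R)-1.2\,\g\,\e\,m\,.
\]
The constraint $\mu(E)=1$ gives $q\,\big|\int_{\{z\in J\}}(1_E-1_B)\,z^{q-1}\,dz\,d\sigma\big|\le m$. As $|z^{q-1}-1|\le4|z-1|$ on $J$, we infer that $|\bar u|\le2S+m$, and thus $\bar u^2\le10^{-232}(2S+m)$. By \eqref{DXW} and \eqref{Wsplit},
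\begin{equation}\label{second}
\frac{D_s(E)}\e\ge0.78\,S-2\,\g\,m\,.
\end{equation}
Adding three times \eqref{second} to \eqref{first}, we obtain $4D_s(E)/\e\ge S+\g m$. In view of \eqref{centered}, this proves \eqref{local}.

\medskip\noindent{\it Step two:} We prove \eqref{local2}. By \eqref{uS}, $\mu(E\Delta B)\le m+1.001\,q\sqrt{2S}$. Recalling that $q/\e=n/s$ and $q\le4$, we get
\[
\mu(E\Delta B)^2\le51\,m^2+2.1\,q^2S\le2.1\,q^2(S+\g m)\le34\,\frac ns\,D_s(E)\,.
\]
Next, take $a$ as in Lemma \ref{lem holes}. We have $\Per(H_a)\ge\nu(H_a)$ by Lemma \ref{lem cal}, and $a^{-\e}\le4$. Hence \eqref{holes} gives
\[
2\,\nu(H_{1/4})\le X(E)+88\,m\,.
\]
On $\{z\ge1/4\}$ the density of $W$ with respect to $\mu$ is at most $16$, so $W(R)\le\nu(H_{1/4})+16\,m$. By \eqref{DXW} and \eqref{Wsplit},
\[
X(E)\le D_s(E)+3S+60\,m+\frac{X(E)}2\,.
\]
Since $X(E)<\infty$, it follows that $X(E)\le2D_s(E)+6S+120\,m$. We conclude by using $S+\g m\le2\,\frac ns\,D_s(E)$, which follows from \eqref{local}.
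\end{proof}

To remove the smallness assumption we use polarization. If $\Sigma$ is a closed half-space and $F'$ is the reflection of $F$ across $\partial\Sigma$, let
\[
F^\Sigma:=\big((F\cup F')\cap\Sigma\big)\cup\big((F\cap F')\setminus\Sigma\big)\,.
\]
We need two standard facts about sets of finite measure. First, $|F^\Sigma|=|F|$ and $P_s(F^\Sigma)\le P_s(F)$; this is the two-point rearrangement inequality for a radially decreasing kernel, see \cite{Ba}. Second, there is a sequence of half-spaces along which the iterated polarizations of $F$ converge in $L^1$ to $B_{r_F}$, see \cite{BS,VS}.

\begin{lemma}\label{lem path}
If $|E|=|B|$ and $\Theta(E)>\Theta_0$, then there is a set $F$ with $|F|=|B|$, $P_s(F)\le P_s(E)$ and $\Theta(F)=\Theta_0$.
\end{lemma}

\begin{proof}
Along a sequence of iterated polarizations of $E$ converging to $B$, the functional $\Theta$ tends to zero. So there are a set $G$ of this sequence (possibly $E$ itself) and a half-space $\Sigma=\{x\cdot\omega\le t_0\}$ such that $\Theta(G)>\Theta_0\ge\Theta(G^\Sigma)$. For $t\ge t_0$ let $\Sigma_t:=\{x\cdot\omega\le t\}$.

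The reflections of $G$ across the hyperplanes $\partial\Sigma_t$ are translates of each other, so $t\mapsto G^{\Sigma_t}$ is continuous in $L^1$. Moreover $|G^{\Sigma_t}\Delta G|\le2|G\setminus\Sigma_t|\to0$ as $t\to\infty$. Hence $\Theta(G^{\Sigma_t})=\Theta_0$ for some $t$, and we take $F=G^{\Sigma_t}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
{\it Step one:} Let $s<1$. By scaling and translating we may assume that $|E|=|B|$ and that $E$ is centered. If $\Theta(E)\le\Theta_0$, then \eqref{local2} and \eqref{DXW} give \eqref{small}, and also \eqref{strong} with the constant $10^9$.

If $\Theta(E)>\Theta_0$, we apply \eqref{local} to a centered translate of the set $F$ of Lemma \ref{lem path}, and find
\[
D_s(E)\ge D_s(F)\ge\frac{\e\,\Theta_0}{12}\ge10^{-239}\,\frac sn\,.
\]
So this case does not occur under the additional assumption of the theorem. Finally, $\beta_s(E;0)^2\le1+D_s(E)$ by \eqref{beta}, and thus
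\[
\mu(E\Delta B)^2+\beta_s(E;0)^2\le5+D_s(E)\le10^{240}\,\frac ns\,D_s(E)\,.
\]

\medskip\noindent{\it Step two:} Let $s=1$. If $E$ is a bounded open set with smooth boundary, then $(1-s)P_s(E)\to\omega_{n-1}P(E)$ as $s\to1^-$, where $\omega_{n-1}$ is the volume of the unit ball of $\R^{n-1}$; see \cite[(1.6)]{F2M3}. Hence $D_s(E)\to D_1(E)$. As $n\ge2$, we also have $\int_E|x-y|^{-s}\,dx\to\int_E|x-y|^{-1}\,dx$ uniformly in $y$. So all the assertions pass to the limit for such sets.

A general set of finite measure and finite perimeter is the $L^1$-limit of bounded smooth open sets whose perimeters converge to $P(E)$ \cite[Chapter 13]{Ma}. Both sides of \eqref{strong} and \eqref{small} are continuous along such a sequence, and the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Inequality \eqref{main} is trivial if $P_s(E)=\infty$, and otherwise it follows from \eqref{strong}. It gives the upper bound in \eqref{twosided}.

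For the lower bound, let $E$ be the union of two balls of volume $|B|/2$ at distance greater than $2$. A unit ball can meet only one of them, and can contain it, so $A(E)=1$. By subadditivity and scaling of $P_s$,
\[
D_s(E)\le2\cdot2^{-(n-s)/n}-1=2^{s/n}-1\le\frac sn\,.
\]
Therefore $C(n,s)\ge n/s$.
\end{proof}

\end{document}
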